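\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.4cm]{geometry}
\setlist{itemsep=1pt,topsep=2pt,parsep=1pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\numberwithin{equation}{section}

\title{Persistence of additive functionals:\\ jumps, sign changes and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

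\begin{abstract}
\noindent
Let $T_z$ be the first time at which the additive functional $\int_0^t f(X_s)\dd s$ of a Markov process reaches the level $z$. Berger, B\'ethencourt and Tardif proved that $\bbP(T_z>t)\sim\cV(z)\varsigma(t)t^{-\theta}$, with $\varsigma$ slowly varying, when $f$ preserves the sign and $X$ never jumps over the origin. We extend their theorem beyond both restrictions and make it uniform in large $z$. We then treat all L\'evy processes and random walks attracted to a non-monotone strictly stable process, with an asymptotically homogeneous $f$. For $f(x)=x$, we obtain the above asymptotics with $\theta=\varrho/(1+\alpha(1-\varrho))$, where $\alpha\in(0,2]$ and $\varrho$ are the index and the positivity parameter of the limit. This proves, in a sharp form, the conjectured universality of the Profeta--Simon exponent. Both results come from one theorem on killed semigroups with a scaling limit, which needs no rate of convergence.\\[3pt]
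\textit{MSC2020 classification:} 60G51; 60G50; 60G52; 60J55.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

For a L\'evy process or a random walk attracted to a strictly stable law, the probability of staying below a fixed level up to time $t$ is determined by the scaling limit, up to a slowly varying factor. This classical fact comes from the Wiener--Hopf factorization, see \cite[Ch.~VI]{Ber}. Our purpose is to establish the same principle for additive functionals, in situations where no factorization is known.

\subsection{The persistence problem}

Given a Markov process $X$ and a real function $f$, set
\[
\zeta_t=\int_0^t f(X_s)\dd s,\qquad \xi_t=\sup_{s\le t}\zeta_s,\qquad T_z=\inf\{t>0:\zeta_t\ge z\}.
\]
We look for an exponent $\theta$, a slowly varying function $\varsigma$ and a function $\cV$ such that
\begin{equation}\label{eq:goal}
\bbP(T_z>t)\sim\cV(z)\,\varsigma(t)\,t^{-\theta}\qquad\text{as }t\to\infty.
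\end{equation}

\subsection{Earlier work and our contribution}

A survey of the subject can be found in \cite{AS}.

\paragraph*{Processes that do not jump over the origin.}
Homogeneous functionals of Brownian motion and of skew-Bessel processes were treated by Isozaki and Kotani \cite{IK} and by Profeta \cite{Pro}. The closest work to ours is that of Berger, B\'ethencourt and Tardif \cite{BBT}. Their Theorem~2.4 gives \eqref{eq:goal} for a null recurrent process under a scaling limit hypothesis and two sign conditions: $xf(x)\ge0$, and $X$ visits $0$ whenever it changes sign. These conditions make $\zeta$ monotone on each excursion of $X$, which reduces the problem to the fluctuations of a bivariate L\'evy process.

\paragraph*{Integrated random walks and L\'evy processes.}
Take $f(x)=x$. Sinai \cite{Sin} found the exponent $1/4$ for the simple random walk. It was extended to walks with exponential moments in \cite{AD13} and with finite variance in \cite{DDG}; Denisov and Wachtel \cite{DW} obtained exact asymptotics. For heavy tails, the results of \cite{DDG,Vys} concern special classes of walks with a spectrally one-sided limit. For a strictly $\alpha$-stable process with positivity parameter $\varrho\in(0,1)$, Profeta and Simon \cite[Thm.~A]{PS} showed that
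\begin{equation}\label{eq:PS}
\bbP(T_z>t)=t^{-\theta+o(1)},\qquad \theta=\frac{\varrho}{1+\alpha(1-\varrho)}\,;
\end{equation}
the corresponding conditioned process is built in \cite{JP}. The validity of \eqref{eq:PS} in the whole domain of attraction is stated as an open conjecture in \cite[\S1.2]{BBT}. For odd homogeneous functionals of stable processes, Simon \cite{Sim07} found the exponent when there are no negative jumps. The extension to asymptotically stable processes is posed as a problem in \cite[\S3.3]{BBT}.

\paragraph*{Our contribution.}
\begin{itemize}
\item We extend \cite[Thm.~2.4]{BBT} to functions $f$ of arbitrary sign and to arbitrary state spaces. The sign conditions are replaced by one inequality on the scaling limit, which they imply and whose threshold is optimal.
\item We prove the conjecture on \eqref{eq:PS}, in the stronger form \eqref{eq:goal} and with no additional hypothesis. Universality of the exponent also holds for asymptotically homogeneous $f$.
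\item We show that \eqref{eq:goal} stays valid when $z$ grows with $t$, as long as $z$ is negligible with respect to the scale of $\zeta_t$. This answers the question on distant barriers in \cite[\S3.3]{BBT}.
\end{itemize}

\section{Main results}

Throughout, $\ee$ is a standard exponential variable, independent of everything else. Regularly varying normalizing functions are taken positive and continuous on $[1,\infty)$.

\subsection{Main results I: processes with a recurrent point}

Let $X$ be a right-continuous strong Markov process on a general state space, started from a point $o$ which is recurrent and regular for itself. Let $f$ be measurable, with $\int_0^t|f(X_s)|\dd s<\infty$ a.s.\ for all $t$. We write $(\tau_l)_{l\ge0}$ for the inverse local time at $o$ and $\Phi$ for its Laplace exponent, and we set
\[
Z_l=\zeta_{\tau_l},\qquad S_l=\xi_{\tau_l}.
\]
Then $Z$ is a L\'evy process. In contrast with \cite{BBT}, $S_l$ may be larger than $\sup_{[0,l]}Z$.

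\begin{assumption}\label{A}
The function $\Phi$ is regularly varying at $0$ with index $\beta\in(0,1]$. For some function $c$, regularly varying at infinity with index $1/\alpha$, where $\alpha\in(0,2]$:
\begin{enumerate}[label=(\alph*)]
\item $(Z_l,S_l)/c(l)$ converges in law as $l\to\infty$ to a pair $(Z^0,S^0)$ with $\bbP(Z^0>0)\in(0,1)$;
\item $\xi_{\ee/q}/c(1/\Phi(q))$ converges in law to a finite random variable as $q\downarrow0$.
\end{enumerate}
\end{assumption}

The role of the positivity parameter is now played by the lower tail exponent
\[
\rho_*=\liminf_{l\to\infty}\frac{-\log\bbP(S^0<l^{-1/\alpha})}{\log l}.
\]

\begin{theorem}\label{thm:rec}
Suppose that Assumption~\ref{A} holds and that $\rho_*<1$. Then $\rho_*>0$, and there are a slowly varying $\varsigma$ and a non-decreasing $\cV:(0,\infty)\to[0,\infty)$ such that, for all $z>0$,
\[
\bbP(T_z>t)=(\cV(z)+o(1))\,\varsigma(t)\,t^{-\beta\rho_*}\qquad\text{as }t\to\infty.
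\]
We have $\cV(z)>0$ as soon as $\bbP(S_l<z,Z_l<0)>0$ for some $l$, hence for all large $z$. If $\cV(z_0)>0$, then \eqref{eq:goal} holds with $\theta=\beta\rho_*$, uniformly for $z_0\le z=o\big(c(1/\Phi(1/t))\big)$.
\end{theorem}

This contains \cite[Thm.~2.4]{BBT}, in the following sense.

\begin{proposition}\label{prop:BBT}
Suppose that Assumptions 1, 2 and 4 of \cite{BBT} hold, with a positivity parameter $\rho\in(0,1)$. Then Assumption~\ref{A} holds, $\rho_*=\rho$, and $\cV>0$ on $(0,\infty)$.
\end{proposition}

\subsection{Main results II: L\'evy processes and random walks}

Let now $X$ be a real L\'evy process or a random walk, started from $x$ under $\bbP_x$, and write $\bbP=\bbP_0$. It need not be recurrent or hit points. For a walk we put $X_t=X_{\lfloor t\rfloor}$, $\zeta_t=\sum_{1\le k\le t}f(X_k)$ and $T_z=\min\{n\ge1:\zeta_n\ge z\}$, and we also allow $z=0$.

\begin{assumption}\label{B}
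\begin{enumerate}[label=(\alph*)]
\item Under $\bbP$, $X_t/a(t)$ converges in law to $X^0_1$. Here $X^0$ is a strictly $\alpha$-stable process with $\alpha\in(0,2]$ and $\varrho:=\bbP(X_1^0>0)\in(0,1)$, and $a$ is regularly varying with index $1/\alpha$.
\item The function $f$ is measurable and locally bounded. As $x\to+\infty$, we have $f(x)\sim c_+\varphi(x)$ and $f(-x)\sim-c_-\varphi(x)$, where $c_\pm>0$ and $\varphi$ is regularly varying with index $\gamma>-\min(1,\alpha)$.
\end{enumerate}
\end{assumption}

In this setting we put $c(t)=t\varphi(a(t))$ and $f_0(x)=|x|^\gamma(c_+\mathbf 1_{\{x>0\}}-c_-\mathbf 1_{\{x<0\}})$. We write $\zeta^0$ and $T_z^0$ for the objects associated with $(X^0,f_0)$.

\begin{theorem}\label{thm:levy}
Under Assumption~\ref{B}, there is $\theta\in(0,\varrho]$, depending only on $(\alpha,\varrho,\gamma,c_+/c_-)$, with the following properties.
\begin{enumerate}[label=(\roman*)]
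\item For $z>0$ and $x\in\bbR$, $t^\theta\,\bbP_x(T_z^0>t)$ has a positive and finite limit.
\item For every $(z,x)$, either $t\mapsto\bbP_x(T_z>t)$ is regularly varying with index $-\theta$, or it is $O(t^{-p})$ for some $p>\theta$. The first case occurs whenever $z>0$, $x\le0$ and $f\le0$ on $(-\infty,0)$.
\item Assume in addition one of the following:
\begin{enumerate}[label=(C\arabic*)]
\item $f$ is non-decreasing;
\item the support of $X_1$ generates the group $\bbZ$, and only $x\in\bbZ$ is considered;
\item for some $t$, the law of $X_t$ has a non-zero absolutely continuous part.
\end{enumerate}
Then there is a slowly varying $\varsigma$, independent of $(z,x)$, such that
\[
\bbP_x(T_z>t)=(\cV(z,x)+o(1))\,\varsigma(t)\,t^{-\theta},
\]
where $\cV(z,x)>0$ exactly in the first case of (ii). If $\cV(z_0,x)>0$, then $\bbP_x(T_z>t)\sim\cV(z,x)\varsigma(t)t^{-\theta}$ uniformly for $z_0\le z=o(c(t))$.
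\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:PS}
Let $X$ satisfy Assumption~\ref{B}(a) and let $f(x)=x$. Then for all $z>0$,
\[
\bbP(T_z>t)\sim\cV(z,0)\,\varsigma(t)\,t^{-\varrho/(1+\alpha(1-\varrho))},\qquad \cV(z,0)>0.
\]
For a random walk this also holds at $z=0$, that is for $\bbP(\zeta_1<0,\dots,\zeta_n<0)$.
\end{corollary}

\subsection{Two examples and a counterexample}\label{sec:ex}

\paragraph*{Gaussian fluctuations, with $f$ of any sign.}
In the setting of Theorem~\ref{thm:rec}, let $\Phi$ be regularly varying with index $\beta\in(0,1]$, and let $Z_1$ be centered with positive finite variance. Suppose that the amplitude $\sup_u|\int_0^uf(\epsilon_s)\dd s|$ of an excursion $\epsilon$ is square integrable under It\^o's measure. Then the theorem applies and the exponent is $\beta/2$, see Section~\ref{sec:check}.

\paragraph*{Nonlinear functionals of walks attracted to Brownian motion.}
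For $\alpha=2$, the exponent in Theorem~\ref{thm:levy}(i) was computed in \cite{IK}; it equals $1/4$ when $c_+=c_-$. So for every walk with $X_n/a(n)$ asymptotically standard normal, and every odd, sign-preserving $f$ satisfying Assumption~\ref{B}(b), $\bbP(T_z>t)$ is regularly varying with index $-1/4$ for all $z>0$.

\paragraph*{The threshold in Theorem~\ref{thm:rec} is optimal.}
Let Assumption~\ref{A} hold with $\beta<1$ and $\rho_*>1$. At rate one in the local time scale, insert independent pauses during which $f=0$, with duration tail asymptotic to $\Phi(1/t)/\log t$. The new process is Markov if the remaining duration is recorded in the state. The pair $(Z,S)$ is unchanged and $\Phi$ is multiplied by $1+o(1)$. The time $\ee/q$ falls in a pause with probability $o(1)$, so Assumption~\ref{A} holds with the same limits. However, one long pause gives $\bbP(T_z>t)\ge t^{-\beta+o(1)}$, and the exponent cannot be $\beta\rho_*$.

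The case $\rho_*>1$ does occur. Let $f(x)=x$ and let $X$ be symmetric stable with index $\alpha_X\in(1,\sqrt2)$, so that Assumption~\ref{A} holds by scaling, with $\beta=1-1/\alpha_X$. In the bound
\[
\bbP(S_l<1)\le\bbP(T_1>l^{1/\beta-\eps})+\bbP(\tau_l<l^{1/\beta-\eps}),
\]
the last term decays faster than any power. Then \eqref{eq:PS} gives $\rho_*\ge1/(\beta(2+\alpha_X))>1$. In particular Theorem~\ref{thm:levy} is not a case of Theorem~\ref{thm:rec}, even for point-recurrent processes.

\section{Ideas of the proof and comments}

\subsection{From one scale to the next}

We follow the distance to the barrier, together with the velocity if needed, along time scales $L^k$. After rescaling, the passage from one scale to the next is a sub-Markov kernel $P_k$, and $P_k$ converges weakly to a kernel $P$. We show that $P$ has a simple leading eigenvalue $L^{-\theta}$ and a spectral gap.

Moments of every order $p<1$, measured in units of time, contract like $L^{-p}$. Since $\theta<1$, this is faster than the loss of mass, so the surviving process remains tight after rescaling. This gives regular variation. To compare two starting points, we prove that the normalized survival probability is close, at every intermediate scale, to the unique harmonic function of the limit.

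\subsection{Comparison with the literature}

We take from \cite{BBT} the excursion framework and the use of exponential times, but not the Wiener--Hopf factorization. The universality proofs of \cite{AD13,DW} rely on strong approximation, and the work \cite{CDPW} on stable walks in cones assumes that the steps are quantitatively close to a stable law. Here weak convergence suffices.

Three familiar ideas enter the proof. Lyapunov functions for non-conservative kernels are standard in the study of quasi-stationarity, see e.g.\ \cite{CV}. Lemma~\ref{lem:cone} is an invariant cone argument in the spirit of the Poincar\'e--Perron theorem. The iteration over scales in Theorem~\ref{thm:ratio} is modelled on the compactness method of Avellaneda and Lin \cite{AL}.

\subsection{Questions left open}

We have no closed formula for $\theta$ for general $(\gamma,c_+/c_-)$, and we do not identify $\varsigma$. The case $\rho_*=1$ and the regime $z\downarrow0$ are not treated. When none of (C1)--(C3) holds, we prove regular variation, but not that the slowly varying factor is the same for all $z$. Finally, our method needs a scaling limit, so it does not recover the Spitzer-type criterion of \cite[Thm.~2.1]{BBT} for positive recurrent processes.

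\subsection{Organization of the paper}

Section~\ref{sec:abs} contains the general theory. It is applied in Sections~\ref{sec:rec} and~\ref{sec:levy}. Appendix~\ref{app:tech} gathers three technical lemmas, and Appendix~\ref{app:stable} studies the killed stable kernel.

\section{Killed semigroups with a scaling limit}\label{sec:abs}

\subsection{Setting}

Let $H$ be $[0,\infty)$ or $[0,\infty)\times\bbR$. Let $(K_s)$ be a measurable semigroup of sub-Markov kernels on a Borel set $E\subset H$, in continuous or discrete time; in the latter case $K_s=K_{\lfloor s\rfloor}$. Put $R_s=\bbE[K_{s\ee}]$.

Let $D_s$ be a diagonal matrix whose entries are regularly varying in $s$, with indices $\kappa_i>0$. Set
\[
\Delta_\lambda=\mathrm{diag}(\lambda^{\kappa_i}),\qquad |y|=\max_i|y_i|^{1/\kappa_i},\qquad W_p(y)=(1\vee|y|)^p,\qquad \|g\|_p=\sup|g|/W_p,
\]
the supremum being over the domain of $g$. Note that $|\Delta_\lambda y|=\lambda|y|$, and that $D_s^{-1}D_{\lambda s}\to\Delta_\lambda$ locally uniformly in $\lambda>0$.

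We assume that each point of $H$ is a limit of points of $E_s:=D_s^{-1}E$ as $s\to\infty$. Given $s_n\to\infty$, functions $g_n$ on $E_{s_n}$ are said to \emph{converge at $y$} to $g(y)$ if $g_n(y_n)\to g(y)$ whenever $E_{s_n}\ni y_n\to y$. Convergence at every point means locally uniform convergence to a continuous function.

The rescaled kernels on $E_s$ are $Q_s^\lambda g=(R_{\lambda s}(g\circ D_s^{-1}))\circ D_s$. We assume that there is a sub-Markov kernel $Q$ on $H$ with the following properties, where $Q^\lambda g=(Q(g\circ\Delta_\lambda))\circ\Delta_\lambda^{-1}$.
\begin{enumerate}[label=(H\arabic*)]
\item If $s_n\to\infty$ and $E_{s_n}\ni y_n\to y$, then $Q^1_{s_n}(y_n,\cdot)\to Q(y,\cdot)$ weakly.
\item For each $p\in(0,1)$ there is $C_p$ such that $Q_s^1W_p\le C_pW_p$ for all large $s$.
\item The map $y\mapsto Q(y,\cdot)$ is continuous in total variation. Each $Q(y,\cdot)$ is absolutely continuous, and either vanishes or has support $H$. Moreover $Q(0,\cdot)=0$.
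\item For some $p_0\in(0,1)$ and $y_0\in H$, $\limsup_{\lambda\to\infty}\lambda^{p_0}Q^\lambda1(y_0)>0$.
\end{enumerate}
By Fatou's lemma, $QW_p\le C_pW_p$. By regular variation, (H1) and (H2) extend to $Q_s^\lambda$ and $Q^\lambda$ for each fixed $\lambda$. We shall often use the following fact, valid for $p<1$:
\begin{equation}\label{eq:smooth}
\begin{gathered}
\text{if $|g_n|\le W_p$ and $g_n$ converges to $g$ at Lebesgue-almost every point,}\\
\text{then $Q_{s_n}^\lambda g_n\to Q^\lambda g$ locally uniformly.}
\end{gathered}
\end{equation}
It follows from Skorokhod's representation and the absolute continuity of $Q$, with uniform integrability given by (H2) for a larger exponent.

A family of measurable functions $u_t:E\to[0,1]$, defined for large $t$, is called \emph{admissible} if
\begin{equation}\label{eq:adm}
0\le u_t-K_su_t\le s/t\qquad\text{for all }s,
\end{equation}
and if $u_t\circ D_t$ converges at almost every point to a function $v$ which is not a.e.\ zero. Then \eqref{eq:adm} also holds for $R_s$. Hence $u_t\circ D_t$ is within $\lambda$ of $Q_t^\lambda(u_t\circ D_t)$. By \eqref{eq:smooth} with $\lambda$ small, the convergence is locally uniform and $v$ may be taken continuous. Writing $v_\lambda=v\circ\Delta_\lambda^{-1}$, we get
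\begin{equation}\label{eq:v}
\lim_{s\to\infty}\|u_{\lambda s}\circ D_s-v_\lambda\|_p=0,\qquad 0\le v_\lambda-Q^{\sigma}v_\lambda\le\sigma/\lambda,
\end{equation}
for $p,\sigma>0$, the limit being locally uniform in $\lambda$. The family $u_t=R_t1$ is admissible, with $v=Q1$, by the lack of memory of $\ee$.

In the rest of the section we fix $p_0<p_1<p<1$, and then $L>1$ so large that
\[
2C_pL^{-p}\le\delta:=L^{-p_1}.
\]

\subsection{The limiting kernel}

Call $g$ \emph{harmonic} if $Q^\lambda g=g$ for all $\lambda>0$.

\begin{proposition}\label{prop:limit}
There are $\theta\in(0,p_0]$ and a continuous harmonic function $h\ge0$ with
\[
h\circ\Delta_\lambda=\lambda^\theta h,\qquad \max_{|y|\le1}h(y)=1,\qquad\{h>0\}=\{Q1>0\},
\]
such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item For every admissible family there is $c_v>0$ such that $\|\lambda^\theta v_\lambda-c_vh\|_{p'}\to0$ as $\lambda\to\infty$, for all $p'\in(p_0,1)$.
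\item Every continuous harmonic $g\ge0$ with $\|g\|_{p_1}<\infty$ is a multiple of $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the space of continuous $g$ on $H$ with $g/W_p\to0$ at infinity, normed by $\|\cdot\|_p$. Set
\[
Pg=(Qg)\circ\Delta_L^{-1}=Q^L(g\circ\Delta_L^{-1}).
\]
This operator is bounded for $\|\cdot\|_p$ and sends compactly supported continuous functions to bounded continuous ones, so it acts on $\mathcal B$. Let $r$ be its spectral radius.

\smallskip\noindent\emph{Step 1: quasi-compactness.}
Let $\chi:H\to[0,1]$ be continuous, compactly supported and equal to $1$ on $\{|y|\le L\}$. For $|y|\ge L$ we have $PW_p(y)\le C_pL^{-p}W_p(y)$, so $\|(1-\chi)P\|\le\delta/2$. By (H3) and uniform integrability, $y\mapsto W_p(y')Q(y,\dd y')$ is continuous in total variation. Hence $\chi P$ is compact by the Arzel\`a--Ascoli theorem, and the essential spectral radius of $P$ is at most $\delta/2$.

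By \eqref{eq:v}, $e_k:=v_{L^{k+1}}-Pv_{L^k}$ satisfies $0\le e_k\le L^{-k}$, and
\begin{equation}\label{eq:duhamel}
v_{L^k}=P^kv+\sum_{i<k}P^{k-1-i}e_i.
\end{equation}
If $r<L^{-p_0}$, this gives $\|v_\lambda\|_p=o(\lambda^{-p_0})$, which contradicts (H4) for $v=Q1$. Therefore $r\ge L^{-p_0}>\delta>1/L$.

\smallskip\noindent\emph{Step 2: the spectral gap.}
We use the Krein--Rutman theorem in the form given in \cite{Nus}: if the spectral radius of a positive operator on a Banach lattice exceeds its essential spectral radius, then it is an eigenvalue of the operator and of its adjoint, with positive eigenvectors. We obtain a non-zero $h\ge0$ in $\mathcal B$ and a non-zero measure $\nu$ with $\nu(W_p)<\infty$, such that $Ph=rh$ and $\nu P=r\nu$. By (H3), $\nu$ has full support, and we may assume that $\nu(h)=1$.

Suppose that $Pg=\omega g$ with $|\omega|=r$ and $g\ne0$. Then $P|g|\ge r|g|$, and both sides have the same $\nu$-integral, so $P|g|=|Pg|$. Evaluating at a point $y$ where $P(y,\cdot)$ has full support, we see that $g$ is a constant multiple of $|g|$. Thus $\omega=r$ and $\nu(g)\neq0$. Applied to $g-\nu(g)h$, this shows that $g=\nu(g)h$. There is no Jordan block, because $(P-r)g=h$ would imply $\nu(h)=0$. Consequently
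\begin{equation}\label{eq:gap}
r^{-k}P^k\longrightarrow \nu(\cdot)\,h\qquad\text{in operator norm.}
\end{equation}
By \eqref{eq:duhamel}, $r^{-k}v_{L^k}\to c_vh$ in $\mathcal B$, where $c_v=\nu(v)+\sum_ir^{-i-1}\nu(e_i)\in(0,\infty)$. Since $L^{-k}=o(r^k)$, \eqref{eq:v} shows that $h$ is harmonic. Hence $\{h>0\}=\{Q1>0\}$ and $h\circ\Delta_L^{-1}=Ph=rh$. As $h$ is continuous and $h(0)=0$, we have $r<1$. So $r=L^{-\theta}$ with $\theta\in(0,p_0]$, and $\|h\|_\theta<\infty$.

\smallskip\noindent\emph{Step 3: proof of (ii).}
There is $C$ such that
\begin{equation}\label{eq:interp}
\|Pg\|_p\le\tfrac23\delta\|g\|_p+C\nu(g)\qquad\text{for all }g\ge0\text{ in }\mathcal B.
\end{equation}
Otherwise there would be $g_n\ge0$ with $\|g_n\|_p=1$, $\nu(g_n)\to0$ and $\|Pg_n\|_p>\frac23\delta$. Any limit point of the precompact sequence $\chi Pg_n$ is non-negative with zero $\nu$-integral, hence vanishes. Then $\limsup\|Pg_n\|_p\le\delta/2$, a contradiction.

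Let $g$ be as in (ii) and put $g_k=g\circ\Delta_{L^k}$. Then $g_k=Pg_{k+1}$, $\nu(g_k)=r^{-k}\nu(g)$ and $\|g_k\|_p\le\delta^{-k}\|g\|_{p_1}$. Iterating \eqref{eq:interp} gives
\[
\|g_k\|_p\le(\tfrac23\delta)^m\|g_{k+m}\|_p+C\nu(g)\sum_{i<m}(\tfrac23\delta)^ir^{-k-i-1}.
\]
Letting $m\to\infty$, we find $\|g_k\|_p=O(r^{-k})$. By \eqref{eq:gap}, $g=P^kg_k\to\nu(g)h$.

\smallskip\noindent\emph{Step 4: conclusion.}
By (ii), $h\circ\Delta_\lambda$ is a multiple of $h$. The factor is continuous and multiplicative in $\lambda$, so it is $\lambda^\theta$. Writing $\lambda=\sigma L^k$ with $\sigma\in[1,L)$, we get (i) for $p'=p$ from Step~2. After the stated normalization, $\theta$ and $h$ are determined by the asymptotics of $Q^\lambda1$. They therefore do not depend on $(p_1,p,L)$, and (i) holds for every $p'$.
\end{proof}

\subsection{Regular variation}

Put $s_k=L^k$ and $r=L^{-\theta}$. Define a kernel from $E_{s_k}$ to $E_{s_{k+1}}$ by
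\[
P_kg=\big(R_{s_{k+1}}(g\circ D_{s_{k+1}}^{-1})\big)\circ D_{s_k}=(Q^1_{s_{k+1}}g)\circ D_{s_{k+1}}^{-1}D_{s_k}.
\]
Given $y\in E$ and an initial index $j$, let $\mu_j$ be the Dirac mass at $D_{s_j}^{-1}y$, and set for $k\ge j$
\[
\mu_{k+1}=\mu_kP_k,\qquad w_k=\mu_k(W_p),\qquad h_k=\mu_k(h).
\]

\begin{lemma}\label{lem:cone}
Let $A$ be large enough, and then $j$ large enough depending on $A$. For all $y\in E$ and $k\ge j$:
\begin{enumerate}[label=(\roman*)]
\item if $0<w_k\le Ah_k$, the same holds at all later indices, and $h_{i+1}/h_i\to r$ as $i\to\infty$;
\item otherwise, $w_{k+1}\le\delta w_k$.
\end{enumerate}
In particular $w_k\le Ah_k+\delta^{k-j}w_j$.
\end{lemma}

\begin{proof}
On $\{|y|\ge L\}$, (H2) gives $P_kW_p\le(\frac12+o(1))\delta W_p$. On $\{|y|\le L\}$, $P_kW_p$ converges uniformly to $PW_p$. The latter function is continuous and vanishes where $h$ does, so it is at most $\delta/2+Ch$ on this compact set. Thus $P_kW_p\le\frac23\delta W_p+Ch$ everywhere, for large $k$.

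Next, $P_kh\to rh$ locally uniformly, and $P_kh=O(W_\theta)$ by (H2). So $\eps_k:=\|P_kh-rh\|_p\to0$. For $A\ge3C/\delta$ we obtain
\[
w_{k+1}\le\delta\max(w_k,Ah_k),\qquad |h_{k+1}-rh_k|\le\eps_kw_k.
\]
Both claims follow once $j$ is so large that $r-A\eps_k\ge\delta$ for $k\ge j$.
\end{proof}

From now on $(u_t)$ is admissible. We call $y\in E$ \emph{persistent} if $t\mapsto u_t(y)$ is regularly varying with index $-\theta$.

\begin{theorem}\label{thm:rv}
If $y$ is not persistent, then $u_t(y)=O(t^{-p_1})$. If $\Gamma\subset\{h>0\}$ is compact, all points of $E\cap D_s\Gamma$ are persistent for $s$ large. If some $K_s(y,\cdot)$ charges the persistent points, then $y$ is persistent.
\end{theorem}

\begin{proof}
Applying \eqref{eq:adm} to $R_{s_{j+1}},\dots,R_{s_k}$ and summing gives
\begin{equation}\label{eq:tele}
0\le u_t(y)-\mu_k(u_t\circ D_{s_k})\le\frac1t\sum_{i=j}^{k-1}\mu_i(1)s_{i+1}.
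\end{equation}
If case (i) of Lemma~\ref{lem:cone} never occurs, then $\mu_k(1)\le w_k=O(s_k^{-p_1})$. Taking $s_k\le t<s_{k+1}$ in \eqref{eq:tele} yields $u_t(y)=O(t^{-p_1})$.

If it does occur, then $h_{k+1}s_{k+1}/(h_ks_k)\to rL>1$, so
\begin{equation}\label{eq:err}
\sum_{i=j}^{k-1}\mu_i(1)s_{i+1}\le Ch_ks_k\qquad\text{for large }k.
\end{equation}
By \eqref{eq:v} and $w_k\le Ah_k$, we get for every $\Lambda>1$
\[
\limsup_{k\to\infty}\sup_{\lambda\in[\Lambda,\Lambda^2]}\Big|\frac{\lambda^\theta u_{\lambda s_k}(y)}{h_k}-c_v\Big|\le A\sup_{\lambda\ge\Lambda}\|\lambda^\theta v_\lambda-c_vh\|_p+C\Lambda^{\theta-1}.
\]
The right-hand side tends to $0$ as $\Lambda\to\infty$. Given $\sigma\ge1$ and $\Lambda\ge L\sigma$, choose $k$ with $t/s_k\in[\Lambda,L\Lambda)$, and apply the bound to $\lambda=t/s_k$ and $\lambda=\sigma t/s_k$. Letting $t\to\infty$ and then $\Lambda\to\infty$ shows that $u_{\sigma t}(y)/u_t(y)\to\sigma^{-\theta}$.

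If $y\in D_s\Gamma$ and $s_j\le s<s_{j+1}$, then for large $s$ the point $D_{s_j}^{-1}y$ lies in a fixed compact subset of $\{h>0\}$. Taking $A$ larger than $W_p/h$ on that set, case (i) occurs at $k=j$. The last assertion follows from $u_t\ge K_su_t$ and Fatou's lemma, which give $t^{p_1}u_t(y)\to\infty$.
\end{proof}

\subsection{A ratio limit theorem}

We now add a compactness hypothesis.
\begin{enumerate}[label=(H\arabic*),start=5]
\item Let $s_n,t_n\to\infty$ and $m_n>0$ satisfy $s_n/(t_nm_n)\to0$. If $g_n:=u_{t_n}\circ D_{s_n}/m_n\le W_{p_1}$, then a subsequence of $(g_n)$ converges at almost every point.
\end{enumerate}

\begin{theorem}\label{thm:ratio}
Assume (H1)--(H5) and fix a persistent point $y_*$. Then $u_t(y)/u_t(y_*)$ converges to a finite limit $\cV(y)$, uniformly on bounded subsets of $E$, and $\cV(y)>0$ if and only if $y$ is persistent. Moreover, for compact $\Gamma\subset\{h>0\}$, we have $u_t(y)\sim\cV(y)u_t(y_*)$ uniformly in $y\in E\cap D_s\Gamma$, as $s\to\infty$ and $t/s\to\infty$.
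\end{theorem}

\begin{proof}
\emph{Step 1: intermediate scales.} Let $m_t(s)=\|u_t\circ D_s\|_{p_1}$. We claim that, as $s\to\infty$ and $t/s\to\infty$,
\begin{equation}\label{eq:harnack}
m_t(s)\ge(s/t)^{p_1}\ \text{ eventually},\qquad\Big\|\frac{u_t\circ D_s}{m_t(s)}-h\Big\|_p\to0.
\end{equation}
Call $(s,t)$ \emph{good} if $m_t(s)\ge(s/t)^{p_1}$ and the supremum defining $m_t(s)$ is unchanged when restricted to $\{|y|\le3\}$.

Take good pairs with $s_n\to\infty$ and $t_n/s_n\to\infty$, and set $g_n=u_{t_n}\circ D_{s_n}/m_{t_n}(s_n)$. By \eqref{eq:adm},
\[
0\le g_n-Q_{s_n}^\lambda g_n\le\lambda(s_n/t_n)^{1-p_1}\to0.
\]
By (H5) and \eqref{eq:smooth}, every subsequence has a further subsequence converging locally uniformly to a continuous harmonic $g\ge0$. Goodness gives $\|g\|_{p_1}=1=\|h\|_{p_1}$, so $g=h$ by Proposition~\ref{prop:limit}(ii). Since $g_n\le W_{p_1}$, we get $\|g_n-h\|_p\to0$.

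The functions $g_n\circ D_{s_n}^{-1}D_{s_n/2}$ then converge locally uniformly to $2^{-\theta}h$. On $\{|y|\ge3\}$ they are at most $(2^{-p_1}+o(1))W_{p_1}$. As $2^{-\theta}>2^{-p_1}$, the pair $(s_n/2,t_n)$ is good for large $n$. Hence there is $\Lambda$ such that
\[
(s,t)\text{ good},\quad s\ge\Lambda,\quad t/s\ge\Lambda\quad\Longrightarrow\quad(s/2,t)\text{ good}.
\]
By Proposition~\ref{prop:limit}(i) and \eqref{eq:v}, both with exponent $p_1$, we may enlarge $\Lambda$ so that all pairs with $t/s\in[\Lambda,2\Lambda]$ and $t$ large are good. By induction, all pairs with $\Lambda\le s\le t/\Lambda$ and $t$ large are good. This proves \eqref{eq:harnack}.

\smallskip\noindent\emph{Step 2: bounded starting points.}
Fix $A,j$ as in Lemma~\ref{lem:cone} and a small $\eps>0$. For $k$ and $t/s_k$ large, \eqref{eq:tele} and \eqref{eq:harnack} give
\begin{equation}\label{eq:key}
\Big|\frac{u_t(y)}{m_t(s_k)}-h_k(y)\Big|\le\eps\,w_k(y)+\Big(\frac{s_k}t\Big)^{1-p_1}\frac1{s_k}\sum_{i=j}^{k-1}\mu_i(1)s_{i+1}.
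\end{equation}
The point $y_*$ falls in case (i) of the lemma. So $w_k(y_*)\le Ah_k(y_*)$ for large $k$, and $\delta^k=o(h_k(y_*))$. For $y$ in a bounded set and $k$ large, it follows that $w_k(y)\le Ah_k(y)+h_k(y_*)$. Fix such a $k$ and let $t\to\infty$; the last term of \eqref{eq:key} vanishes uniformly in $y$. Thus, for all large $t$,
\[
1+\frac{u_t(y)}{u_t(y_*)}=(1+O(\eps))\Big(1+\frac{h_k(y)}{h_k(y_*)}\Big),
\]
with a constant depending only on $A$. The last factor is bounded on our set and does not depend on $t$. Hence the ratio is uniformly Cauchy. If $y$ is persistent, exchanging $y$ and $y_*$ shows that $\cV(y)>0$. Otherwise $\cV(y)=0$ by Theorem~\ref{thm:rv}.

\smallskip\noindent\emph{Step 3: distant starting points.}
Let $y\in E\cap D_s\Gamma$ with $s_k\le s<s_{k+1}$. Apply \eqref{eq:harnack} to $y$, and \eqref{eq:key} with \eqref{eq:err} to $y_*$. For $s$ and $t/s$ large,
\[
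\frac{u_t(y)}{u_t(y_*)}=(1+O(\eps))\,\frac{h(D_{s_k}^{-1}y)}{h_k(y_*)}.
\]
Letting $t\to\infty$, the same estimate holds for $\cV(y)$, which concludes the proof.
\end{proof}

\section{Processes with a recurrent point: proof of Theorem~\ref{thm:rec}}\label{sec:rec}

We apply Section~\ref{sec:abs} in the local time scale, with $E=(0,\infty)$, $D_s=c(s)$ and
\[
K_lg(z)=\bbE[g(z-Z_l);S_l<z],\qquad Qg(z)=\bbE\big[g(z-\ee^{1/\alpha}Z^0);\ \ee^{1/\alpha}S^0<z\big].
\]
The strong Markov property at $\tau_l$ shows that $(K_l)$ is a semigroup.

\subsection{Verification of the hypotheses}

Let $(Z^{(i)},S^{(i)})$ be independent copies of $(Z^0,S^0)$. Cutting the path at $\tau_l,\tau_{2l},\dots,\tau_{nl}$ and letting $l\to\infty$ gives
\begin{equation}\label{eq:stab}
\Big(\sum_{i\le n}Z^{(i)},\ \max_{i\le n}\big(Z^{(1)}+\dots+Z^{(i-1)}+S^{(i)}\big)\Big)\overset{d}{=}n^{1/\alpha}(Z^0,S^0).
\end{equation}
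So $Z^0$ is strictly stable and takes both signs; it has a density with support $\bbR$. For $n=2$, \eqref{eq:stab} gives $\bbP(S^{(1)}=0)=\bbP(S^{(1)}=0,\,Z^{(1)}+S^{(2)}\le0)$. Since $S^{(2)}\ge Z^{(2)}$ is unbounded, this forces $S^0>0$ a.s. Hence $\ee^{1/\alpha}S^0$ has no atom, and (H1) follows from Assumption~\ref{A}(a). Lemma~\ref{lem:sup} at time $s(1+\ee)$ and Potter's bounds give (H2).

Given $(Z^0,S^0)$, the variable $\ee^{1/\alpha}Z^0$ has a density. The conditional version of $Q(z,\cdot)$ is obtained by restricting this density to an interval that depends continuously on $z$, then reflecting and translating it. By dominated convergence, $Q(z,\cdot)$ is absolutely continuous and is continuous in total variation. Clearly $Q(0,\cdot)=0$.

For the support, let $z>0$ and $0<\eps<z'$. Choose $M$ with $\bbP(|z-Z^0-z'|<\eps,\,S^0<M)>0$. Impose this event on $n$ copies and divide \eqref{eq:stab} by $n$. With positive probability,
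\[
|z-n^{1/\alpha-1}Z^0-z'|<\eps\qquad\text{and}\qquad n^{1/\alpha-1}S^0\le(z-z'+\eps)^++M/n.
\]
The last bound is smaller than $z$ for large $n$. The resulting strict inequalities survive a small change of the factor $n^{1/\alpha-1}$, so $Q(z,(z'-\eps,z'+\eps))>0$. This proves (H3).

Finally, $Q^\lambda1(1)=\bbP(S^0<(\lambda\ee)^{-1/\alpha})\ge\frac12\bbP(S^0<\lambda^{-1/\alpha})$, so (H4) holds for any $p_0\in(\rho_*,1)$. By Proposition~\ref{prop:limit}(i) and Lemma~\ref{lem:taub}, $\bbP(S^0<\lambda^{-1/\alpha})\sim C\lambda^{-\theta}$ with $C>0$. Thus the exponent $\theta$ of Section~\ref{sec:abs} equals $\rho_*$, and $\rho_*>0$.

\subsection{Conclusion of the proof}

Define $u_t(z)=\bbP(\xi_{\ee/q}<z)$, where $q$ is given by $\Phi(q)=1/t$. Then $K_lu_t(z)=\bbP(\xi_{\tau_l+\ee/q}<z)\le u_t(z)$. By lack of memory,
\[
u_t(z)-K_lu_t(z)\le\bbP(\ee/q\le\tau_l)\le l\Phi(q)=l/t.
\]
By Assumption~\ref{A}(b), the monotone functions $u_t\circ D_t$ converge at each continuity point of the limiting distribution function. So the family is admissible. Monotonicity in $z$ and Helly's theorem give (H5).

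Theorems~\ref{thm:rv} and~\ref{thm:ratio} now apply, and all large $z$ are persistent. Fix a persistent $z_*$. Then $U(t):=\bbP(T_{z_*}>t\ee)=u_{1/\Phi(1/t)}(z_*)$ is regularly varying with index $-\beta\rho_*$, and
\[
\bbP(T_z>\lambda t\ee)/U(t)\to\cV(z)\lambda^{-\beta\rho_*}\qquad\text{for all }\lambda>0.
\]
Lemma~\ref{lem:taub} gives the first claim, with $\varsigma(t)=t^{\beta\rho_*}U(t)/\Gamma(1-\beta\rho_*)$.

For the uniformity, let $t_n\to\infty$ and $z_0\le z_n=o(c(1/\Phi(1/t_n)))$. Passing to a subsequence, either $z_n$ is bounded, or $z_n=c(s_n)$ with $s_n\to\infty$ and $s_n\Phi(1/t_n)\to0$. Note that $\cV(z_n)\ge\cV(z_0)>0$. In both cases Theorem~\ref{thm:ratio} yields
\[
\frac{\bbP(T_{z_n}>\lambda t_n\ee)}{\cV(z_n)U(t_n)}\to\lambda^{-\beta\rho_*},
\]
and Lemma~\ref{lem:taub} applies again. Lastly, if $\bbP(S_l<z,Z_l<-\eps)>0$, then $K_{nl}(z,\cdot)$ charges $(z+n\eps,\infty)$ for every $n$, so $z$ is persistent. \qed

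\subsection{Proof of Proposition~\ref{prop:BBT}, and the Gaussian example}\label{sec:check}

Let $g$ be the last visit to $o$ before $\ee/q$, and write $l_q=1/\Phi(q)$. By the last-exit decomposition \cite[Prop.~4.2]{BBT}, whose proof only uses the compensation formula, the paths before and after $g$ are independent, and
\begin{equation}\label{eq:last}
\bbE[F(\zeta_g,\xi_g)]=\int_0^\infty\bbE\big[\mathrm e^{-q\tau_{ul_q}}F(Z_{ul_q},S_{ul_q})\big]\dd u.
\end{equation}
The integrand is bounded by $\mathrm e^{-u}\sup|F|$.

Under the assumptions of \cite{BBT}, $\Phi$ is regularly varying with index $\beta$. For a suitable $c$, the process $(q\tau_{ul_q},Z_{ul_q}/c(l_q))_{u\ge0}$ converges in law, and so does $(\zeta_{\ee/q}-\zeta_g)/c(l_q)$. The sign conditions give $S_l=\sup_{[0,l]}Z$ and $\xi_{\ee/q}=\xi_g\vee\zeta_{\ee/q}$. So (a) holds, and (b) follows from \eqref{eq:last} by dominated convergence and independence.

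Here $S^0$ is the supremum on $[0,1]$ of a stable process with positivity parameter $\rho$. Therefore $\bbP(S^0<\eps)\sim C\eps^{\alpha\rho}$ by \cite[Prop.~VIII.2]{Ber}, and $\rho_*=\rho$. Finally, $Z$ is the difference of two independent non-zero subordinators without drift. Hence $\bbP(S_l<z,Z_l<0)>0$ for any $z>0$ and small $l$. \qed

\medskip
In the first example of Section~\ref{sec:ex}, take $c(l)=\sqrt l$. The rescaled process $Z$ converges to a Brownian motion, and the convergence is automatically joint with that of the rescaled subordinator \cite[Lem.~B.4]{BBT}. By square integrability, the largest amplitude up to local time $l$ is $o(\sqrt l)$ in probability. The local time at $\ee/q$ is exponential with mean $l_q$. So $S_l-\sup_{[0,l]}Z$ and $\xi_{\ee/q}-\xi_g$ are negligible after rescaling, and the argument above gives Assumption~\ref{A} with $\rho_*=1/2$.

\section{L\'evy processes and random walks: proof of Theorem~\ref{thm:levy}}\label{sec:levy}

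Let $G=\bbZ$ when proving (iii) under (C2), and $G=\bbR$ otherwise. Take $E=(0,\infty)\times G$ in continuous time and $E=[0,\infty)\times G$ in discrete time. For $y=(z,x)$, put $Y_t=(z-\zeta_t,X_t)$ and $Y_t^0=(z-\zeta_t^0,X_t^0)$. We use
\[
D_s=\mathrm{diag}(c(s),a(s)),\qquad K_sg(y)=\bbE_x[g(Y_s);T_z>s],\qquad Qg(y)=\bbE_x[g(Y^0_\ee);T_z^0>\ee].
\]
The indices are $\kappa_1=1+\gamma/\alpha>0$ and $\kappa_2=1/\alpha$. By self-similarity, $Q^\lambda$ is obtained by replacing $\ee$ with $\lambda\ee$. Our admissible family is $u_t(y)=R_t1(y)=\bbP_x(T_z>t\ee)$.

\subsection{Regular variation}

Hypothesis (H3) is Proposition~\ref{prop:stable}. Hypothesis (H2) follows from Lemma~\ref{lem:inv}(i) at time $s(1+\ee)$ and Potter's bounds. For $y_0=(1,-1)$, \cite[Prop.~VIII.2]{Ber} gives
\[
Q^\lambda1(y_0)\ge\tfrac12\bbP_{-1}\big(\sup\nolimits_{[0,\lambda]}X^0<0\big)\sim C\lambda^{-\varrho},
\]
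so (H4) holds with $p_0=\varrho$.

We check (H1) at $y=(z,x)$. If $z>0$, the continuity of $Q1$ shows that $\bbP_x(\sup_{[0,\ee]}\zeta^0=z)=0$, and Lemma~\ref{lem:inv}(ii) applies. If $z=0$ and $x\ge0$, monotonicity in $z$ gives $\limsup Q^1_{s_n}1(y_n)\le Q1(\eps,x)$, which tends to $Q1(0,x)=0$ with $\eps$. If $z=0$ and $x<0$, then $X$ stays below $xa(s_n)/2$ up to time $\eps s_n$, with a probability close to one for small $\eps$. On this event $f(X)<0$ for large $n$, so there is no killing, and the limit point $Y_\eps^0$ has a positive first coordinate. The Markov property at time $\eps s_n$ reduces the claim to the case $z>0$, up to an error that vanishes with $\eps$.

Part (i) now follows from Proposition~\ref{prop:limit} and Lemma~\ref{lem:taub}. It shows that $\theta$ depends only on $(\alpha,\varrho,\gamma,c_+/c_-)$, since multiplying $X^0$ or $f_0$ by a positive constant only changes the starting point. The dichotomy in (ii) follows from Theorem~\ref{thm:rv} and Lemma~\ref{lem:taub}.

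The compact set $\Gamma=\{y\in H:|y|=1,\,x\le0\}$ is contained in $\{h>0\}$. Hence all points of $E$ with $x$ below some fixed negative level are persistent. It remains to reach this region without being killed, when $z>0$, $x\le0$ and $f\le0$ on $(-\infty,0)$. A walk does so by taking only negative steps. This also works for $z=0$ if $f<0$ on $(-\infty,0)$.

In continuous time, pick $t>0$ with $t\sup_{[0,1]}|f|<z$. As $X$ is not a subordinator, $\bbP(X_t<-3\eps)>0$ for some $\eps\in(0,1)$. On this event, there is a rational time before $t$ at which $X$ is within $\eps$ of $\sup_{[0,t]}X$. Considering the increments after such a time, we find $t'\le t$ with
\[
\bbP\big(\sup\nolimits_{[0,t']}X\le\eps,\ X_{t'}\le-2\eps\big)>0.
\]
Impose this event on $n$ successive blocks. During the first block $\zeta<z$. Afterwards $X$ stays negative, and it ends below $-2n\eps$. This completes the proof of (ii).

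\subsection{Compactness and conclusion of the proof}

Let $g_n$ be as in (H5). It is non-decreasing in $z$. For each rational point $q\in H$, fix $q_n\in E_{s_n}$ tending to $q$, and extract a subsequence along which all the $g_n(q_n)$ converge. Let $g^*(y)$ and $g_*(y)$ be the largest and smallest limit points of $g_n(y_n)$, over all sequences $y_n\to y$. These functions are semicontinuous, and we must show that they agree almost everywhere.

Under (C1), $g_n$ is also non-increasing in $x$. Comparing through an intermediate rational point, we get
\begin{equation}\label{eq:mono1}
g^*(z,x)\le g_*(z+\eps,x-\eps)\qquad\text{for all }\eps>0.
\end{equation}

Under (C2) or (C3), we use the local limit theorem in total variation. Under (C3), the law of $X_n/a(n)$ converges in total variation to that of $X_1^0$. Under (C2), the same is true once each atom is spread uniformly over its lattice cell. See \cite[Thms.~4.4.1 and 4.2.1]{IL}, together with Scheff\'e's lemma.

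Let $y_n\to(z,x)$ and $y_n'\to(z',x')$ in a fixed bounded set, with $z'>z+2\eps$, and let $\sigma\in(0,1)$. Start two processes from $D_{s_n}y_n$ and $D_{s_n}y_n'$, and run them for a time $\lfloor\sigma s_n\rfloor$. For a periodic walk, add less than one period to the second duration, so that the final velocities lie in the same residue class. By the local limit theorem, they can be coupled so that their final velocities agree, with a failure probability tending to at most
\[
\|\bbP_x(X_\sigma^0\in\cdot)-\bbP_{x'}(X_\sigma^0\in\cdot)\|_{\mathrm{TV}}.
\]
For small $\sigma$, both additive functionals stay in $[-\eps c(s_n),\eps c(s_n)]$ with a probability close to one, by Lemma~\ref{lem:inv}(ii). When these events all occur, the second process is alive and ends further from the barrier than the first.

By \eqref{eq:adm}, $g_n(y_n)$ is, up to $o(1)$, the expectation of $g_n$ at the rescaled endpoint on the survival event, and likewise for $y'_n$. These variables are uniformly integrable, uniformly in $\sigma$, by $g_n\le W_{p_1}$ and Lemma~\ref{lem:inv}(i). Choosing first $\sigma$ and then $|x-x'|$ small, we obtain
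\[
\limsup_n\big(g_n(y_n)-g_n(y_n')\big)\le\omega_\eps(|x-x'|),\qquad\text{where }\omega_\eps(0+)=0.
\]
We use this twice, through rational points tending to $(z+3\eps,x)$, and get
\begin{equation}\label{eq:mono2}
g^*(z,x)\le g_*(z+6\eps,x)\qquad\text{for all }\eps>0.
\end{equation}

By \eqref{eq:mono1} or \eqref{eq:mono2}, the intervals $(g_*(y),g^*(y))$ are disjoint along each line of a fixed direction. Only countably many of them are non-empty on each line, so $g_*=g^*$ a.e.\ by Fubini's theorem. This proves (H5).

Part (iii) follows from Theorem~\ref{thm:ratio} and Lemma~\ref{lem:taub}, exactly as in Section~\ref{sec:rec}. For distant barriers, note that $D_s^{-1}(c(s),x)\to(1,0)$ and $h(1,0)>0$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:PS}]
The identity function satisfies Assumption~\ref{B}(b) and (C1), and it is negative on $(-\infty,0)$. So $(z,0)$ is persistent for $z>0$, and for $z=0$ in discrete time. Comparing Theorem~\ref{thm:levy}(i) with \eqref{eq:PS} identifies $\theta$.
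\end{proof}

\appendix

\section{Technical lemmas}\label{app:tech}

\begin{lemma}\label{lem:taub}
Let $F_n\ge0$ be non-increasing on $(0,\infty)$, and let $\theta\in(0,1)$ and $w\ge0$. If $\bbE[F_n(\lambda\ee)]\to w\lambda^{-\theta}$ for all $\lambda>0$, then $F_n(1)\to w/\Gamma(1-\theta)$.
\end{lemma}

\begin{proof}
By the continuity theorem for Laplace transforms \cite[\S XIII.1]{Fel}, $\int_0^uF_n\to wu^{1-\theta}/\Gamma(2-\theta)$ for all $u>0$. These functions of $u$ are concave, so their one-sided derivatives converge too.
\end{proof}

\begin{lemma}\label{lem:sup}
Let $U$ be a L\'evy process or a random walk started from $0$. Suppose that $U_t/a(t)$ converges in law, where $a$ is regularly varying with index $1/\alpha$. Then $U_t^*=\sup_{[0,t]}|U|$ satisfies $\sup_{t\ge1}\bbE[(U_t^*/a(t))^{\alpha p}]<\infty$ for all $p\in(0,1)$.
\end{lemma}

\begin{proof}
The convergence also holds at the level of processes \cite{Sko}, so there is $M$ with $\bbP(U_t^*\le Ma(t))\ge1/2$ for all $t\ge1$. For integers $t,n\ge1$, cutting $[0,nt]$ into $n$ blocks gives $\bbP(U_t^*\le2Ma(nt))^n\ge1/2$. Hence $\bbP(U_t^*>2Ma(nt))\le1/n$. We conclude with Potter's bound $a(nt)\le Cn^{1/(\alpha p')}a(t)$, where $p<p'<1$.
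\end{proof}

\begin{lemma}\label{lem:inv}
Under Assumption~\ref{B}, with the notation of Section~\ref{sec:levy}:
\begin{enumerate}[label=(\roman*)]
\item for $p\in(0,1)$ there is $C$ such that $\bbE_x[\sup_{u\le s}W_p(D_s^{-1}Y_u)]\le CW_p(D_s^{-1}y)$ for all $s\ge1$ and $y=(z,x)$;
\item if $s_n\to\infty$ and $x_n/a(s_n)\to x$, then $(\zeta_{s_nu}/c(s_n),X_{s_nu}/a(s_n))_{u\ge0}$ under $\bbP_{x_n}$ converges in law to $(\zeta^0,X^0)$ under $\bbP_x$, in the Skorokhod topology.
\end{enumerate}
\end{lemma}

\begin{proof}
For a walk, the time integrals below are sums. Fix $\eta$ with $\max(0,-\gamma)<\eta<\min(1,\alpha)$. The local limit theorems of Gnedenko and Stone \cite[\S8.4]{BGT} imply that $\sup_x\bbP(X_s\in[x,x+1])\le C/a(s)$ for $s\ge1$. Therefore $\sup_x\bbE_x[(1+|X_s|)^{-\eta}]\le Ca(s)^{-\eta}$. By Karamata's theorem,
\[
J_s(\eta):=\frac1s\int_0^s\Big(\frac{1+|X_u|}{a(s)}\Big)^{-\eta}\dd u
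\]
has a mean bounded by some $M$, uniformly in $x$ and $s\ge1$. Ordering the times and using the Markov property gives $\bbE_x[J_s(\eta)^m]\le m!\,M^m$ for all integers $m\ge1$.

Local boundedness of $f$ and Potter's bounds give, for all $x$ and $s\ge1$,
\begin{equation}\label{eq:potter}
\frac{|f(x)|}{\varphi(a(s))}\le C\Big(\frac{|x|}{a(s)}\Big)^{\alpha+\gamma}+C\Big(\frac{1+|x|}{a(s)}\Big)^{-\eta}.
\end{equation}
Thus $\sup_{[0,s]}|\zeta|/c(s)\le C(X_s^*/a(s))^{\alpha+\gamma}+CJ_s(\eta)$. Since $(\alpha+\gamma)/\kappa_1=\alpha$, part (i) follows from Lemma~\ref{lem:sup}.

For (ii), the rescaled $X$ converges by \cite{Sko}, and $f(a(s)\,\cdot)/\varphi(a(s))\to f_0$ uniformly on compact subsets of $\bbR\setminus\{0\}$. So the joint convergence holds once the integrand is multiplied by a continuous cutoff which vanishes near $0$ and equals $1$ outside $[-\eps,\eps]$. Take $\eta<\eta'<\min(1,\alpha)$. By \eqref{eq:potter}, the part removed in one unit of rescaled time has, for large $s$, a mean at most
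\[
C\eps^{\alpha+\gamma}+C\eps^{\eta'-\eta}\sup_x\bbE_x[J_s(\eta')].
\]
This vanishes with $\eps$. The same holds in the limit, because $\sup_x\bbE_x[|X_u^0|^{-\eta'}]\le Cu^{-\eta'/\alpha}$.
\end{proof}

A diagonal argument applied to (ii) shows that the law of $(\zeta^0,X^0)$ under $\bbP_x$ is weakly continuous in $x$.

\section{The killed stable kernel}\label{app:stable}

\begin{proposition}\label{prop:stable}
The kernel $Q$ of Section~\ref{sec:levy} satisfies (H3), and $Q((z,x),\cdot)\ne0$ if and only if $z>0$ or $x<0$.
\end{proposition}

\begin{proof}
Let $N_\eps(y,\cdot)$ be the law of $Y^0_{\eps\ee}$ without killing, and set $Q(y,\cdot)=0$ for $y\notin H$. By lack of memory,
\begin{equation}\label{eq:N}
\|Q(y,\cdot)-N_\eps Q(y,\cdot)\|_{\mathrm{TV}}\le2\eps+\bbP_x(T_z^0\le\eps\ee).
\end{equation}
The right-hand side tends to $0$ with $\eps$, locally uniformly on $\{z>0\}\cup\{x<0\}$.

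\smallskip\noindent\emph{Step 1: smoothing at a non-zero velocity.}
Let $\tilde X$ be a copy of $X^0$ on $[0,1]$, started from $0$. We can write $\tilde X=X'+J\psi$, where $0\le\psi\le1$, $\psi_1=1$, and $J$ has a density given $(X',\psi)$. If $\alpha=2$, take $J=\tilde X_1$ and $\psi_w=w$. If $\alpha<2$, let $J$ be the jump of largest modulus and $\psi$ the indicator that it has occurred. Its conditional law is then a normalized restriction of the L\'evy measure.

By scaling, under $\bbP_{x'}$ the pair $\big(\zeta^0_{\eps\ee}/\eps,\,(X^0_{\eps\ee}-x')/\eps^{1/\alpha}\big)$ has the law of $\Psi_{\eps,x'}(\ee,J)$, where
\[
\Psi_{\eps,x'}(u,j)=\Big(u\int_0^1f_0\big(x'+(\eps u)^{1/\alpha}(X_w'+j\psi_w)\big)\dd w,\ \ u^{1/\alpha}(X_1'+j)\Big).
\]
Fix $(X',\psi)$, and let $\eps\to0$ and $x'\to x\ne0$. Since $f_0$ is smooth near $x$, this map converges in $C^1$, on compact subsets of $(0,\infty)\times\bbR$, to the diffeomorphism $(u,j)\mapsto(uf_0(x),u^{1/\alpha}(X_1'+j))$. On each compact rectangle it is eventually injective. By the change of variables formula, the images of a continuous compactly supported density converge in $L^1$. By approximation, so do the images of any density. Integrating over $(X',\psi)$, the law of our pair converges in total variation to an absolutely continuous law $\pi$.

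Consequently, for $\eps$ small and $y'=(z',x')$ near $y$, $N_\eps(y',\cdot)$ is close in total variation to the image of $\pi$ under $(u,w)\mapsto(z'-\eps u,x'+\eps^{1/\alpha}w)$. For fixed $\eps$, this image is absolutely continuous and depends continuously on $y'$ in total variation. Moreover $Q$ sends absolutely continuous measures to absolutely continuous measures: for a fixed path of increments, $(z,x)\mapsto Y_t^0$ is a shear followed by a translation. With \eqref{eq:N}, we obtain continuity and absolute continuity at all points of $\{z>0,x\ne0\}\cup\{x<0\}$.

\smallskip\noindent\emph{Step 2: the points $y=(z,0)$ with $z>0$.}
As $y'\to y$, $N_\eps(y',\cdot)$ converges weakly to $N_\eps(y,\cdot)$. Apart from a mass at most $\bbP_0(T_z^0\le\eps\ee)$, the latter is carried by the points of Step~1. Skorokhod's representation and \eqref{eq:N}, with $\eps\to0$, give both properties at $y$.

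\smallskip\noindent\emph{Step 3: the support.}
Write $y\rightsquigarrow y'$ if $y'$ belongs to the support of $Q(y,\cdot)$. The measures $Q(y,\cdot)$ and $QQ(y,\cdot)$ are equivalent, and $Q$ is continuous on $\{z>0\}$. So the relation is transitive through points with $z>0$. By right-continuity, $y\rightsquigarrow y'$ as soon as every neighbourhood of $y'$ is visited before killing with positive probability.

A real L\'evy process with unbounded variation, or with arbitrarily small jumps of both signs, stays in $(-\eps,\eps)$ during $[0,t]$ with positive probability, for all $\eps,t>0$; see \cite{Sim01} or \cite[Prop.~1.1]{AD09}. This applies to $X_t^0-bt$ for every $b\in\bbR$, so $X^0$ can follow any straight line. Horizontal lines give
\[
(z,x)\rightsquigarrow(z-tf_0(x),x)\qquad\text{if }x\ne0,\ t>0\text{ and both first coordinates are positive.}
\]
Steep lines give $(z,x)\rightsquigarrow(z,x')$ for $z>0$ and $xx'>0$, and hence for $x'=0$ because supports are closed. From $(z,0)$ one reaches arbitrarily close points with either sign of the velocity, since $\varrho\in(0,1)$.

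We can therefore raise the first coordinate at negative velocities, lower it at positive ones, and change the velocity at will with an arbitrarily small displacement. So $Q(y,\cdot)$ has full support if $z>0$. A point $(0,x)$ with $x<0$ leads to a point with $z>0$, and the same conclusion holds.

\smallskip\noindent\emph{Step 4: the points $y=(0,x)$ with $x\ge0$.}
We claim that $\zeta^0$ takes positive values immediately, $\bbP_x$-a.s. This is clear for $x>0$. For $x=0$, Step~3 and scaling show that $\bbP_0(\zeta_t^0>0)$ is a positive constant, and Blumenthal's zero-one law gives the claim. So $Q(y,\cdot)=0$. By weak continuity in $x$, we also have $Q1(y')\to0$ as $y'\to y$.
\end{proof}

\end{document}
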